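\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Volume growth under the Ricci flow]
{On volume growth under the Ricci flow and the Gromov-Hitchin-Thorpe inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that after a complete Ricci flow has run for time $t$, its geodesic balls satisfy Bishop's volume bound for Ricci curvature $-\frac{1}{2t}$, up to a factor depending only on the dimension. No curvature assumption is made, and the exponential growth rate is sharp. We use this to prove the conjecture of Fang, Zhang and Zhang that the Gromov-Hitchin-Thorpe inequality extends from Einstein four-manifolds to non-singular solutions of the normalized Ricci flow. We also obtain the optimal volume growth rate of gradient expanding Ricci solitons.
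\end{abstract}
\maketitle

\section{The results}

A smooth family of Riemannian metrics $g(t)$ on a connected manifold $M^n$, $n\ge 2$, is a {\it complete Ricci flow} if each $g(t)$ is complete and
$$\partial_t g=-2Rc. \eqno(1.1)$$
Our model is the flow on hyperbolic space with $Rc=-\frac{1}{2t}g$, $t>0$. At time $t$, its balls of radius $r$ have volume
$$V_t(r)=|\mathbb S^{n-1}|\int_0^r\Big(\frac{\sinh ks}{k}\Big)^{n-1}ds,
\qquad k=\frac{1}{\sqrt{2(n-1)t}}.$$

Every complete Ricci flow starting at time $0$ has scalar curvature at least that of the model. There is no such bound for the Ricci curvature, so Bishop's theorem does not apply. For gradient shrinking solitons, Cao and Zhou \cite{CZ} overcame the same difficulty by combining the second variation of arc length with the soliton equation so that the uncontrolled Ricci terms disappear. We carry their idea over to arbitrary Ricci flows and obtain the following.

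\begin{theorem}
Let $(M^n,g(t))$, $0<t\le T$, be a complete Ricci flow. Then
$$\Vol_{g(t)}(B_{g(t)}(x,r))\le C_n V_t(r)
\le C_n'\,t^{n/2}\exp\Big(\sqrt{\tfrac{n-1}{2t}}\;r\Big)$$
for all $x\in M$, $r>0$ and $t\in(0,T]$. The constants $C_n$ and $C_n'$ depend only on $n$.
\end{theorem}

\begin{remark}
The model shows that the exponent cannot be lowered. We do not know whether one can take $C_n=1$. On closed manifolds, upper volume bounds at scales $r\le\sqrt t$ were proved by Q. S. Zhang \cite{QZ} and Chen-Wang \cite{CW}. Bamler \cite{Ba} obtained a bound with dimensional constants, which for large $r$ has the form $Ct^{n/2}e^{Cr^2/t}$. The point of Theorem 1.1 is the sharp rate when $r\gg\sqrt t$.
\end{remark}

Now let $M$ be closed. The {\it volume entropy} of a metric $g$ and the {\it minimal volume entropy} of $M$ are
$$h(g)=\lim_{r\to\infty}\frac1r\log\Vol(\widetilde B(x,r)),
\qquad h(M)=\inf_g h(g)\Vol(M,g)^{1/n},$$
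where $\widetilde B(x,r)$ is a ball in the universal cover. When $M$ is oriented, its simplicial volume satisfies
$$\frac{n^{n/2}}{n!}\,\|M\|\le h(M)^n. \eqno(1.2)$$
This is Gromov's inequality \cite{Gr}, with the constant of Besson-Courtois-Gallot \cite{BCG1} (see also \cite{Ko2}).

Following Hamilton \cite{Ha}, a solution of the volume-normalized Ricci flow is called {\it non-singular} if it exists for all positive time with uniformly bounded curvature. Fang-Zhang-Zhang \cite{FZZ} proved that a closed oriented four-manifold with such a solution admits an $F$-structure of positive rank, or admits a shrinking soliton, or satisfies $2\chi\ge3|\tau|$. Here $\chi$ is the Euler characteristic and $\tau$ is the signature. They conjectured that the last alternative can be strengthened to
$$2\chi(M)-3|\tau(M)|\ge\frac{1}{1296\pi^2}\|M\|, \eqno(1.3)$$
which holds for Einstein manifolds by Gromov \cite{Gr} and Kotschick \cite{Ko1}. When $\|M\|=0$, the conjecture reduces to their theorem. The remaining case is settled by our second result.

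\begin{theorem}
Let $M$ be a closed oriented four-manifold with $\|M\|>0$, or more generally with $h(M)>0$. Suppose $M$ carries a solution $\tilde g(\tilde t)$, $0\le\tilde t<\infty$, of the normalized Ricci flow whose scalar curvature is at most $C(1+\tilde t)$ for some constant $C$. Then
$$2\chi(M)-3|\tau(M)|\ \ge\ \frac{1}{54\pi^2}\,h(M)^4\ \ge\ \frac{1}{81\pi^2}\,\|M\|.$$
\end{theorem}

\begin{remark}
The first inequality is an equality for hyperbolic four-manifolds, by \cite{BCG2}. For Einstein metrics it is due to Kotschick \cite{Ko2}. The inequality $2\chi\ge3|\tau|$ was extended to solutions with bounded scalar curvature, under sign conditions on the Yamabe invariant, by Ishida \cite{Is} and Zhang-Zhang \cite{ZZ}. Baykur-Ishida \cite{BI} state the conjecture for solutions with bounded scalar curvature on manifolds with $\|M\|\neq0$ and negative Perelman invariant. Theorem 1.2 covers that form as well.
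\end{remark}

Theorem 1.1 has two further consequences, valid in every dimension.

\begin{corollary}
Let $(M^n,g,f)$ be a complete gradient expanding Ricci soliton, with $Rc+\nabla^2f=-\frac12g$. Then, for all $x\in M$ and $r>0$,
$$\Vol(B(x,r))\le C_n'\,e^{\sqrt{(n-1)/2}\;r}.$$
\end{corollary}

\begin{remark}
Hyperbolic space with constant $f$ attains this rate. The best earlier bound known to us without curvature assumptions is $Ce^{\sqrt{n-1}\,r}$, due to Munteanu-Wang \cite{MW}.
\end{remark}

\begin{corollary}
Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed manifold $M^n$. Then, for $t>0$,
$$h(g(t))\le\sqrt{\frac{n-1}{2t}},\qquad
\Vol(M,g(t))\ge\Big(\frac{2t}{n-1}\Big)^{n/2}h(M)^n. \eqno(1.4)$$
If moreover $T=\infty$ and $g(0)$ has scalar curvature $R\ge-n(n-1)$, then
$$\Vol(M,g(0))\ge (n-1)^{-n}h(M)^n. \eqno(1.5)$$
\end{corollary}

\begin{remark}
If $M$ is hyperbolic, the right side of (1.5) is its hyperbolic volume \cite{BCG2}. Thus Schoen's volume conjecture \cite{Sc} holds for every metric whose Ricci flow exists for all time. We prove nothing about that conjecture for flows which become singular. Note also that the scalar curvature bound alone does not give the entropy bound in (1.4): Kazaras-Song-Xu \cite{KSX} constructed metrics with $R\ge-6$ and $h>2$ on closed hyperbolic three-manifolds.
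\end{remark}

\section{Evolution of the distance function}

The aim of this section is a differential inequality for the distance function in which no curvature term appears.

\smallskip
We begin with some known facts. The first is due to B.-L. Chen (Corollary 2.3 in \cite{Ch}).

\begin{lemma}
Every complete Ricci flow on $M^n\times[0,T]$ satisfies $R\ge-\frac{n}{2t}$ for $t>0$.
\end{lemma}

Let $g(t)$, $t\in[a,b]$, be any smooth family of complete metrics, with distance $d=d_t(x,y)$, and fix $o\in M$. For $t$ near $t_0$, the metrics $g(t)$ are uniformly close to $g(t_0)$ on the compact closure of $B_{g(t_0)}(o,2r)$, so this ball contains $B_{g(t)}(o,r)$. It follows that $d$ is locally Lipschitz in $(x,y,t)$ and that the sets $\{(x,t):d_t(o,x)\le r\}$ are compact.

Call a pair $(x,y)$ {\it regular} at time $t$ if $y\ne x$ and $y$ is not in the cut locus of $x$. For each $x$, almost every $y$ has this property. Near a regular pair, $d$ is smooth in $(x,y,t)$ and
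$$\partial_td=\frac12\int_0^d(\partial_tg)(\dot\gamma,\dot\gamma)\,ds, \eqno(2.1)$$
where $\gamma$ is the unit speed minimizing geodesic from $x$ to $y$. For $0<r\le d$, the second variation of arc length gives
$$\big(\Delta d(x,\cdot)\big)(\gamma(r))\le
\int_0^r\big[(n-1)\dot\phi^2-\phi^2Rc(\dot\gamma,\dot\gamma)\big]ds \eqno(2.2)$$
whenever $\phi$ is piecewise smooth with $\phi(0)=0$ and $\phi(r)=1$.

Finally, the distance to a closed set is locally semiconcave outside that set \cite{MM}. Hence $d_t(o,\cdot)$ is locally semiconcave away from $o$, and $d_t$ is locally semiconcave on $M\times M$ away from the diagonal.

The next lemma is a form of Perelman's Lemma 8.3(a) in \cite{P}. We need it only to localize.

\begin{lemma}
Let $g(t)$, $t\in[a,b]$, be a complete Ricci flow. There is a locally Lipschitz function $\eta\ge0$ on $M\times[a,b]$, locally semiconcave in space and with compact sublevel sets, such that at each time
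$$(\partial_t-\Delta)\eta\ge0\quad\text{almost everywhere on } M.$$
\end{lemma}

\begin{proof}
Let $K$ be the maximum of $|Rc|$ on the compact set $\{(x,t):d_t(o,x)\le1\}$. Take $\phi(s)=\min\{s,1\}$ in (2.2) and use (2.1). Wherever $(o,x)$ is regular and $d_t(o,x)\ge1$, we get
$$(\partial_t-\Delta)d_t(o,\cdot)\ge-(n-1)-\int_0^1(1-s^2)Rc(\dot\gamma,\dot\gamma)\,ds\ge-(n-1)-K.$$
Choose a smooth nondecreasing function $\beta$ with $\beta(s)=0$ for $s\le1$ and $\beta(s)=s-2$ for $s\ge3$. Then $\eta=\beta(d_t(o,\cdot))+C(t-a)$ has the required properties when $C$ is large.
\end{proof}

We now rescale so that the model becomes stationary. For $t>0$, put
$$\hat g=\frac{g(t)}{2(n-1)t},\qquad \sigma=\frac{\log t}{2(n-1)}. \eqno(2.3)$$
Then (1.1) turns into
$$\partial_\sigma\hat g=-2S,\qquad S=Rc+(n-1)\hat g, \eqno(2.4)$$
and $\partial_\sigma-\Delta_{\hat g}=2(n-1)t\,(\partial_t-\Delta_g)$. The bound $R\ge-\frac n{2t}$ becomes $\tr S\ge0$. In the rest of this section and in Section 3, distances, volumes, traces and Laplacians refer to $\hat g$ unless stated otherwise.

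In geodesic polar coordinates $(r,\xi)$ about $x$, write the volume element inside the cut locus as
$$dV(y)=q(x,y)\,\sinh^{n-1}r\;dr\,d\xi. \eqno(2.5)$$
Thus $q>0$ at regular pairs, $q\to1$ as $y\to x$, and $q\equiv1$ on the model. Let
$$\mathcal L=\partial_\sigma-\Delta_x-\Delta_y$$
be the heat operator on $M\times M$.

\begin{proposition}
For any complete solution of (2.4), at every regular pair,
$$\mathcal L\cosh d\ \ge\ 2(\log q-n)\cosh d.$$
\end{proposition}

\begin{proof}
Write $S(s)=S(\dot\gamma(s),\dot\gamma(s))$. By (2.1) and (2.4),
$$\partial_\sigma d=-\int_0^dS(s)\,ds. \eqno(2.6)$$
The choice $\phi(s)=\sinh s/\sinh r$ in (2.2) gives
$$\big(\Delta d(x,\cdot)\big)(\gamma(r))\le(n-1)\coth r-\int_0^r\frac{\sinh^2s}{\sinh^2r}\,S(s)\,ds. \eqno(2.7)$$
Apply this with $r=d$ to $\gamma$ and to the reversed geodesic, and add:
$$(\Delta_x+\Delta_y)d\le2(n-1)\coth d-\int_0^d\frac{\sinh^2s+\sinh^2(d-s)}{\sinh^2d}\,S(s)\,ds.$$
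We subtract this from (2.6) and use the identity
$$\sinh^2d=\sinh^2s+\sinh^2(d-s)+2\cosh d\,\sinh s\,\sinh(d-s).$$
The result is
$$\mathcal Ld\ge-2\coth d\,\Big(n-1+\int_0^d\frac{\sinh s\,\sinh(d-s)}{\sinh d}\,S(s)\,ds\Big). \eqno(2.8)$$

One curvature integral is left, and the volume element controls it. Indeed, along $\gamma$ we have $\partial_r\log q=\Delta d(x,\cdot)-(n-1)\coth r$. Integrating (2.7) over $0<r<d$ and changing the order of integration,
\begin{align*}
\log q(x,y)&\le-\int_0^d\sinh^2s\,(\coth s-\coth d)\,S(s)\,ds\\
&=-\int_0^d\frac{\sinh s\,\sinh(d-s)}{\sinh d}\,S(s)\,ds.
\end{align*}
This is the same integral as in (2.8). Therefore
$$\mathcal Ld\ge2\coth d\,(\log q-n+1).$$
Since $|\nabla_xd|=|\nabla_yd|=1$, we have $\mathcal L\cosh d=\sinh d\;\mathcal Ld-2\cosh d$, and the proposition follows.
\end{proof}

\begin{remark}
In Proposition 2.1 of \cite{CZ}, which builds on \cite{FMZ}, the Ricci terms of the second variation formula are traded for derivatives of the soliton potential. Here (2.6) and the volume element take over that role. The operator $\mathcal L$ was applied to the distance function by Bamler \cite{Ba}, who proved that $(\partial_t-\Delta_x-\Delta_y)d_t^2$ is bounded below by a dimensional constant under (1.1). What we gain is the term $\log q$, together with equality on hyperbolic space.
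\end{remark}

\section{Volume growth of complete Ricci flows}

In this section we integrate Proposition 2.1 to prove Theorem 1.1. As in the volume estimate of \cite{CZ}, the divergence theorem leaves only the scalar curvature, and it has a favorable sign.

\medskip
Let $g(t)$, $t\in[a,b]$, be a complete Ricci flow with $a\ge0$. Let $\eta$ be as in Lemma 2.2, and rescale by (2.3). Set
$$u(r)=(\cosh r)^{-1/2},\qquad I(L)=|\mathbb S^{n-1}|\int_0^Lu(r)\sinh^{n-1}r\,dr.$$
For fixed $L>0$ and $\varepsilon>0$, put $\mu=(1-u(L))^{-1}$ and define
$$\Psi(x,y,\sigma)=\big(u(d(x,y))-u(L)-\varepsilon\eta(x)\big)_+,\qquad
Z(x,\sigma)=\int_M\Psi(x,y,\sigma)\,dV(y).$$
Where $\Psi>0$, we have $d(x,y)<L$ and $\eta(x)<1/\varepsilon$. So, on compact intervals of $\sigma$, both $\Psi$ and $Z$ are Lipschitz and compactly supported. By monotone convergence,
$$\lim_{\varepsilon\to0}Z(x,\sigma)\ge(u(r)-u(L))\Vol(B(x,r))\qquad\text{for } 0<r<L. \eqno(3.1)$$

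\begin{lemma}
Suppose $\tr S\ge-\Lambda$ for a constant $\Lambda\ge0$. Then, for almost every $\sigma$ and every Lipschitz function $\varphi\ge0$ on $M$,
$$\int_M\big(\varphi\,\partial_\sigma Z+\langle\nabla\varphi,\nabla Z\rangle\big)dV
\le\int_M\varphi\,\big(e^nI(L)+(\Lambda-\mu)Z\big)dV.$$
\end{lemma}

\begin{proof}
The function $u(d)$ is smooth near the diagonal. It is locally semiconvex elsewhere, because $u$ is smooth and decreasing. Hence $\Psi$, as the maximum of two locally semiconvex functions, is locally semiconvex on $M\times M$. By Alexandrov's theorem it has a second order expansion in $(x,y)$ almost everywhere. Its distributional Laplacian is the sum of the pointwise Laplacian, which is integrable, and a nonnegative singular measure.

We claim that, almost everywhere,
$$\mathcal L\Psi+\mu\Psi\le e^n\,\frac{u(d)}{q}\,\mathbf 1_{\{d<L\}}. \eqno(3.2)$$
On $\{\Psi=0\}$ the function $\Psi$ is at its minimum. So $\mathcal L\Psi\le0$ almost everywhere on that set, and (3.2) holds there. On $\{\Psi>0\}$ we use Lemma 2.2, the convexity of $w\mapsto w^{-1/2}$ and Proposition 2.1 to get
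$$\mathcal L\Psi\le\mathcal L\,u(d)\le-\tfrac12(\cosh d)^{-3/2}\mathcal L\cosh d\le(n-\log q)\,u(d).$$
Since $u\le1$, we also have $\Psi\le u(d)-u(L)\le(1-u(L))u(d)$ there, that is, $\mu\Psi\le u(d)$. Now $\log z\le z/e$ gives $n+1-\log q\le e^n/q$, which proves (3.2).

When (3.2) is integrated in $y$, the factor $q$ cancels against the volume element (2.5). Thus
$$\int_M\mathcal L\Psi\,dV(y)\le e^nI(L)-\mu Z. \eqno(3.3)$$
Next, $\partial_\sigma dV=-\tr S\,dV\le\Lambda\,dV$, so that
$$\partial_\sigma Z\le\int_M\partial_\sigma\Psi\,dV(y)+\Lambda Z. \eqno(3.4)$$
Finally, regard $\varphi(x)$ as a function on $M\times M$. Integrating by parts and discarding the singular measure,
$$\int_M\langle\nabla\varphi,\nabla Z\rangle\,dV
=\int_{M\times M}\langle\nabla\varphi,\nabla\Psi\rangle
\le-\int_{M\times M}\varphi\,(\Delta_x+\Delta_y)\Psi. \eqno(3.5)$$
Multiply (3.4) by $\varphi$, integrate, add (3.5), and apply (3.3).
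\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We may assume that the flow is smooth and complete on $[0,T]$. The general case follows by applying this one to $g(\,\cdot+\delta)$, which gives the bound $C_nV_{t-\delta}(r)$, and letting $\delta\to0$. By Lemma 2.1 we can then take $\Lambda=0$ in Lemma 3.1. We will show that
$$Z\le A:=e^n(1-u(L))I(L). \eqno(3.6)$$

The support of $Z(\cdot,\sigma)$ lies in a compact subset of $M$ that is independent of $\sigma$. As $t\to0$, the $\hat g$-balls of radius $L$ centered in this subset converge uniformly to a Euclidean ball. So $q\le2$ on these balls when $\sigma$ is sufficiently negative. For such $\sigma$, the inequality $\Psi\le(1-u(L))u(d)$ gives
$$Z\le2(1-u(L))I(L)\le A.$$
Now take $\varphi=(Z-A)_+$ in Lemma 3.1. Since $dV$ is nonincreasing and $e^nI(L)=\mu A$, for almost every $\sigma$ we have
$$\frac{d}{d\sigma}\int_M\varphi^2dV\le2\int_M\varphi\,\partial_\sigma Z\,dV
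\le-2\int_M\big(|\nabla\varphi|^2+\mu\varphi^2\big)dV\le0.$$
The locally Lipschitz function $\int_M\varphi^2dV$ vanishes for sufficiently negative $\sigma$, so it vanishes identically. This proves (3.6).

By (3.1) and (3.6), for $0<r<L$,
$$\Vol(B(x,r))\le e^n\,\frac{1-u(L)}{u(r)-u(L)}\,I(L). \eqno(3.7)$$
In what follows, $c$ and $C$ are positive constants depending only on $n$. If $r\le1$, take $L=2r$. Then
$$1-u(L)\le Cr^2,\qquad u(r)-u(L)\ge cr^2,\qquad I(L)\le Cr^n,$$
so $\Vol(B(x,r))\le Cr^n$. If $r\ge1$, take $L=r+1$. Since $n-\frac32>0$,
$$u(r)-u(L)\ge ce^{-r/2},\qquad I(L)\le Ce^{(n-\frac32)r},$$
so $\Vol(B(x,r))\le Ce^{(n-1)r}$. In both cases,
$$\Vol(B(x,r))\le C_n|\mathbb S^{n-1}|\int_0^r\sinh^{n-1}s\,ds.$$
Scaling back to $g(t)$ gives the first inequality of the theorem. The second follows from $\sinh s\le e^s$ and $(n-1)k=\sqrt{(n-1)/(2t)}$.
\end{proof}

\begin{proof}[Proof of Corollary 1.1]
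On a complete gradient Ricci soliton, the vector field $\nabla f$ is complete \cite{Zh}. Let $\Phi_t$, $t>0$, be the diffeomorphisms generated by $t^{-1}\nabla f$ with $\Phi_1=\mathrm{id}$. Then $t\,\Phi_t^*g$ is a complete Ricci flow on $(0,\infty)$ which equals $g$ at $t=1$. Apply Theorem 1.1 at that time.
\end{proof}

\section{Long-time solutions on closed manifolds}

We now turn to closed manifolds and prove Corollary 1.2 and Theorem 1.2. We work with the unscaled flow $g(t)$ and write $V(t)=\Vol(M,g(t))$.

\begin{proof}[Proof of Corollary 1.2]
Theorem 1.1, applied to the universal cover, gives the first inequality in (1.4). The second follows because $h(M)^n\le h(g(t))^nV(t)$.

If $R\ge-n(n-1)$ at $t=0$, the maximum principle gives
$$R\ge-\frac{n(n-1)}{1+2(n-1)t}.$$
Since $V'=-\int_MR\,dV$, we get $V(t)\le(1+2(n-1)t)^{n/2}V(0)$. Together with (1.4), this yields
$$V(0)\ge\Big(\frac{2(n-1)t}{1+2(n-1)t}\Big)^{n/2}\frac{h(M)^n}{(n-1)^n}.$$
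Letting $t\to\infty$ proves (1.5).
\end{proof}

In the next proof, the Gauss-Bonnet and signature formulas are used along the flow as in \cite{FZZ} and \cite{ZZ}. The new input is (1.4).

\begin{proof}[Proof of Theorem 1.2]
After scaling, $\tilde g$ has unit volume. Let $g(t)$, $0\le t<T$, be the corresponding solution of (1.1), so that
$$\tilde g=V^{-1/2}g,\qquad \tilde t=\int_0^tV^{-1/2},\qquad\int_0^TV^{-1/2}=\infty.$$
By (1.4),
$$v(t):=\frac{V(t)}{t^2}\ge\frac49\,h(M)^4>0. \eqno(4.1)$$
If $T$ were finite, $V^{-1/2}$ would be bounded on $[0,T)$, which is impossible. Hence $T=\infty$. Moreover, (4.1) gives $\tilde t\le C(1+\log t)$ for $t\ge1$. Here and below, $C$ is independent of $t$.

Put $P=R+\frac2t$. The scalar curvature of $\tilde g$ is $V^{1/2}R$, so the hypothesis, (4.1) and Lemma 2.1 imply
$$0\le P\le\frac{C(1+\log t)}{t}\qquad\text{for } t\ge1.$$
Also,
$$\int_MP\,dV=-V'+\frac2tV=-t^2v'.$$
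Thus $v$ is nonincreasing, with a limit $v_\infty\ge\frac49h(M)^4$. For $j\ge1$ we obtain
$$2^{-j}\int_{2^j}^{2^{j+1}}\!\!\int_MP^2\,dV\,dt\le Cj\,\big(v(2^j)-v(2^{j+1})\big). \eqno(4.2)$$
The differences $v(2^j)-v(2^{j+1})$ are summable, while $\sum1/j$ diverges. So the right side of (4.2) tends to zero along a subsequence.

Let $E$ be the traceless Ricci tensor. The Gauss-Bonnet and signature formulas give
$$4\pi^2(2\chi\pm3\tau)=\int_M\Big(2|W^\pm|^2+\frac{R^2}{24}-\frac{|E|^2}{2}\Big)dV.$$
From $\partial_tR=\Delta R+2|Rc|^2$ we compute
$$V''=\int_M\Big(\frac{R^2}{2}-2|E|^2\Big)dV.$$
Eliminate $E$, and use $R^2\le P^2+4/t^2$. At every time $t>0$,
$$4\pi^2(2\chi-3|\tau|)\ge\frac{V''}{4}-\frac1{12}\int_MR^2dV
\ge\frac{V''}{4}-\frac v3-\frac1{12}\int_MP^2dV. \eqno(4.3)$$

Choose a smooth function $\zeta\ge0$, supported in $(1,2)$, with integral $1$. Integrating by parts twice,
$$\int\zeta(z)V''(2^jz)\,dz=\int\zeta''(z)\,z^2\,v(2^jz)\,dz\longrightarrow2v_\infty
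\qquad\text{as } j\to\infty.$$
Evaluate (4.3) at $t=2^jz$, integrate against $\zeta(z)\,dz$, and let $j\to\infty$ along the subsequence chosen above. We find
$$4\pi^2(2\chi-3|\tau|)\ge\frac{v_\infty}{2}-\frac{v_\infty}{3}
=\frac{v_\infty}{6}\ge\frac{2}{27}\,h(M)^4.$$
This is the first inequality of the theorem. The second is (1.2), which reads $h(M)^4\ge\frac23\|M\|$ when $n=4$.
\end{proof}

Our last result refines the entropy bound in (1.4) to a monotonicity statement. It is an equality for hyperbolic metrics.

\begin{proposition}
Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed manifold $M^n$ with $h(g(0))>0$. Then
$$h(g(t))^{-2}-\frac{2t}{n-1}$$
is nondecreasing in $t$.
\end{proposition}

\begin{proof}
All metrics on $M$ are bi-Lipschitz equivalent, so $h(g(t))>0$ for every $t$. It suffices to compare time $0$ with a later time $t_1$. Choose $a>0$ with $h(g(0))^2<\frac{n-1}{2a}$. Lift the flow to the universal cover, translate time so that it is defined on $[a,a+t_1]$, and rescale by (2.3). Since $M$ is compact, $\tr S\ge-\Lambda$ for some $\Lambda\ge0$.

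At the initial time $\sigma_0$, the rescaled metric has volume entropy less than $n-1$. Hence $\Vol(B(x,r))\le Ce^{(n-1)r}$, uniformly in $x$ by cocompactness. Summing over annuli of unit width gives
$$Z(\cdot,\sigma_0)\le C_1e^{(n-\frac32)L},$$
with $C_1$ independent of $L\ge1$ and $\varepsilon$. Let $B(\sigma)$ solve
$$B'=\Lambda B+e^nI(L),\qquad B(\sigma_0)=C_1e^{(n-\frac32)L}.$$
Lemma 3.1 with $\varphi=(Z-B)_+$ gives $\frac d{d\sigma}\int\varphi^2dV\le3\Lambda\int\varphi^2dV$, so $\varphi\equiv0$. Thus $Z\le C_2e^{(n-\frac32)L}$ at the final time, with $C_2$ independent of $L$ and $\varepsilon$.

By (3.1) with $L=r+1$, the final rescaled metric has volume entropy at most $n-1$. This means that
$$h(g(t_1))^{-2}\ge\frac{2(a+t_1)}{n-1}.$$
Now let $\frac{2a}{n-1}$ increase to $h(g(0))^{-2}$.
\end{proof}

\begin{remark}
On a closed oriented surface of genus at least two, the area increases at the constant rate $4\pi|\chi|$, and $h^2\cdot\mathrm{Area}\ge2\pi|\chi|$ by Katok's inequality \cite{Ka} (see also \cite{BCG2}). Proposition 4.1 therefore shows that $h^2\cdot\mathrm{Area}$ is nonincreasing along the Ricci flow from any initial metric. Manning \cite{Ma} proved this for initial metrics of negative curvature.
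\end{remark}

\end{document}
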